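\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\C{\mathbb C}\def\R{\mathbb R}\def\D{\mathbb D}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fh{\mathfrak h}
\def\fk{\mathfrak k}\def\fl{\mathfrak l}\def\fn{\mathfrak n}
\def\fq{\mathfrak q}\def\fu{\mathfrak u}
\def\cA{\mathcal A}\def\cM{\mathcal M}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cU{\mathcal U}\def\cX{\mathcal X}
\def\gl{\lambda}\def\gL{\Lambda}\def\tW{\tilde W}
\def\Ad{\operatorname{Ad}}\def\tr{\operatorname{tr}}
\def\gr{\operatorname{gr}}\def\im{\operatorname{im}}
\def\supp{\operatorname{supp}}
\begin{document}
\title{Local solvability of invariant differential systems\\
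on compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D$ be an invariant differential operator between homogeneous
vector bundles over a compact symmetric space. We prove that the
equation $Du=f$ has smooth local solutions as soon as it has a formal
power series solution at each point. There is no hypothesis on the
rank of the space or on the symbol of $D$. Hence the Poincar\'e lemma
holds for every formally exact complex of invariant operators.
\end{abstract}

\section{Introduction}

A principal use of the Paley--Wiener theorem on $\R^n$ is to solve
differential equations. It shows that a single equation with constant
coefficients is solvable, and it underlies the deeper theorem of
Ehrenpreis, Malgrange and Palamodov, by which a {\it system} $Du=f$ is
solvable on a convex open set whenever $f$ satisfies the algebraic
compatibility conditions (see \cite{Hor}, Thm.\ 7.6.13).

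Helgason \cite{Hel} carried the first result over to scalar operators
on Riemannian symmetric spaces of the noncompact type. For systems on
these spaces, the case of trivial bundles was announced in \cite{OSW},
and resolutions of Harish-Chandra modules were treated by Kashiwara and
Schmid \cite{KS}. Olbrich and Palmirotta \cite{OP} formulated the
general statement as a conjecture and proved it for the hyperbolic
plane. On spaces of the compact type, \'Olafsson and Schlichtkrull
\cite{OS} obtained a local Paley--Wiener theorem for $K$-invariant
functions. It was extended to $K$-finite functions in \cite{OS2} and
to line bundles in \cite{HO}.

Here we prove the theorem on systems for every compact symmetric space
$X=U/K$, for arbitrary homogeneous vector bundles, and with no
condition of $K$-finiteness. Like the theorem of \cite{OS} it is
local; global solvability fails because of small denominators. As an
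illustration, let $D_1,\dots,D_r$ belong to the algebra $\D(X)$ of
scalar invariant operators. The theorem says that the equations
$$D_1u=f_1,\quad\dots,\quad D_ru=f_r$$
have a smooth solution near each point if and only if
$\sum E_if_i=0$ for every relation $\sum E_iD_i=0$ in $\D(X)$.
Symmetry of the space is essential, since Lewy's unsolvable operator is
invariant on ${\rm U}(2)/{\rm U}(1)$.

Several special cases have long been known. For a torus the statement
is the Euclidean theorem. A single nonzero bi-invariant operator on a
Lie group is locally solvable (see \cite{Hel}, \cite{Duflo}). The case
of analytic data, and that of elliptic complexes, are covered by the
formal theory of Spencer and Goldschmidt (see \cite{Gold}, \cite{Sp}).
In higher rank, however, invariant systems can have real characteristics
of varying multiplicity, and we know of no earlier general result for
smooth data, even for the scalar systems above.

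The paper is organized as follows. The theorem is stated in Section
\ref{s:main}. It is proved by descent to symmetric subspaces $X_L$
whose semisimple part has lower rank. The descent is made twice.
In Sections \ref{s:Fourier}--\ref{s:hol} we treat data that are
analytic along the curved factor and smooth along the flat one. For
this we invert the complex horospherical transforms on every $K$-type,
with exponential bounds. The functional equation in Section
\ref{s:descent} follows the pattern of Bernstein's, and uses a
finite dimensional representation as in Vogan and Wallach \cite{VW}.
The idea of clearing denominators by a multiplier adapted to the
$K$-type, and then averaging over the Weyl group, is taken from
Gimperlein, Kr\"otz, Kuit and Schlichtkrull \cite{GKKS}.

In Sections \ref{s:beams}--\ref{s:proof} we reduce smooth data to such
partially analytic data. A section is written as a superposition of
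beams, which concentrate on the translates of $X_L$, and on which
invariant operators act exactly as operators on $X_L$. This is in the
spirit of coherent states, of the FBI transform \cite{Sj}, and of
Gindikin's horospherical transform \cite{Gin}. Section \ref{s:ex}
contains examples.

Our method gives no explicit size for the neighborhood on which the
solution exists, and it does not give an integral representation of
the solutions of $Du=0$.

\section{Basic notation}
\label{s:notation}

Let $U$ be a connected compact Lie group, not necessarily semisimple,
with an involution $\theta$, and let $U^\theta_0\subset K\subset
U^\theta$. Put $X=U/K$, $o=eK$ and $X_\C=U_\C/K_\C$. We write
$\fu=\fk\oplus\fq$ for the eigenspace decomposition, and $\fg=\fu_\C$.
The length of the highest weight of a $K$-type $\gamma$ is denoted by
$|\gamma|$, and a subscript $\gamma$ indicates an isotypic component.
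The letters $C,c$ denote positive constants which may change from
line to line.

Let $(\tau,V_\tau)$ be a finite dimensional unitary representation of
$K$. A {\it section of} $\tau$ is a $V_\tau$-valued function with
$f(gk)=\tau(k)^{-1}f(g)$. The group acts on sections by left
translation. Let $\cP_n(\tau)$ be the space of linear forms on
sections which depend only on the $n$-jet at $o$, and let
$$\cP(\tau)=\textstyle\bigcup_n\cP_n(\tau)\simeq
\cU(\fg)\otimes_{\cU(\fk)}V_\tau^*.$$
This is a Noetherian and projective $(\fg,K)$-module. Its algebraic
dual is the space of formal sections at $o$. Transposition identifies
the invariant differential operators $D$ from $\tau_0$ to $\tau_1$ with
the $(\fg,K)$-maps $d\colon\cP(\tau_1)\to\cP(\tau_0)$ (compare
\cite{OP}, Section 2).

Since $\ker d$ is finitely generated, there is an invariant operator
$D'$ from $\tau_1$ to some $\tau_2$ with $\im d'=\ker d$. We call it a
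{\it compatibility operator} for $D$. By linear algebra, $Du=f$ has a
formal solution at a point if and only if $D'f$ vanishes to infinite
order there. Thus the condition $D'f=0$ on an open set means formal
solvability at all its points.

\section{Main theorem}
\label{s:main}

\begin{thm}\label{t:main}
Let $D$ be an invariant differential operator from $\tau_0$ to $\tau_1$
on a compact symmetric space $X$, with compatibility operator $D'$.

{\rm (i)} Every open neighborhood $\Omega$ of $o$ contains an open
neighborhood $\Omega'$ with the following property. For each smooth
section $f$ on $\Omega$ with $D'f=0$ there is a smooth section $u$ on
$\Omega'$ with $Du=f$.

{\rm (ii)} For each germ $f$ of a distribution section with $D'f=0$
there is a germ $u$ of a distribution section with $Du=f$.

Thus a complex of invariant operators that is exact on formal power
series is exact on the sheaves of smooth sections and of distribution
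sections.
\end{thm}

The induction requires flat parameters. Let $Y=\C^j\times\R^m$ with
coordinates $(\zeta,t)$, and let $\cQ$ be the algebra of polynomials in
the $\partial/\partial\zeta_i$ and $\partial/\partial t_i$. An invariant
operator on $X\times Y$ is a finite sum of products of invariant
operators on $X$ with elements of $\cQ$. Section \ref{s:notation}
applies to these, with $\cP(\tau)\otimes\cQ$ in place of $\cP(\tau)$.
Let $\cA(\tau)$ be the space of germs at $(o,0)$ of smooth sections on
$X_\C\times Y$ that are holomorphic along $X_\C\times\C^j$.

\begin{thm}\label{t:hol}
Let $D$ be an invariant operator on $X\times Y$. If $f\in\cA(\tau_1)$
and $D'f=0$, then $f\in D\cA(\tau_0)$.
\end{thm}

We prove Theorem \ref{t:hol}, and then Theorem \ref{t:main}(i) for
$X\times\R^m$, each by induction on the rank of the semisimple part of
$X$. Locally $X$ is the product of that part and a flat factor, and
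the latter can be moved into the parameter space. Hence in the
inductive steps we may assume that {\it $U$ is semisimple and simply
connected}, so that $K=U^\theta$ is connected. It suffices to treat
germs, by the following lemma.

\begin{lemma}\label{l:lift}
Consider smooth sections, or sections that are partially holomorphic
as above. Suppose that $Du=f$ is solvable for every germ $f$ with
$D'f=0$. Then for each neighborhood $\Omega$ there is a neighborhood
$\Omega'$ on which it is solvable for all such $f$ defined on $\Omega$.
If $f$ depends smoothly or holomorphically on further parameters, or
is rapidly decreasing in a discrete index, then $u$ can be chosen with
the same properties.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the space of solutions of $D'f=0$ on $\Omega$. Let
$\Omega_i$ be a countable neighborhood basis, and $\mathcal F_i$ the
space of pairs $(f,u)$ with $f\in\mathcal F$ and $Du=f$ on $\Omega_i$.
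These are nuclear Fr\'echet spaces. By the theorems of Baire and Banach,
one of the maps $\mathcal F_i\to\mathcal F$ is onto. It remains onto
after taking the completed tensor product with any Fr\'echet space
(see \cite{Tr}, Ch.\ 43 and 50).
\end{proof}

\section{The Fourier transform at the origin}
\label{s:Fourier}

Let $\fa\subset i\fq$ be maximal abelian, and let
$\fh=\fh_m\oplus\fa$ be maximal abelian in $i\fu$. Let
$\Delta\subset\fh^*$ be the root system, $\tW$ its Weyl group, and $W$
the Weyl group of the restricted roots. We fix compatible positive
systems, and $\rho$ is the half sum of $\Delta^+$. The stabilizer
$\tW_\fa$ of $\fa$ in $\tW$ restricts onto $W$, and elements of
$\fa^*$ that are conjugate under $\tW$ are conjugate under $W$.

We identify the center $Z$ of $\cU(\fg)$ with the $\tW$-invariant
polynomials on $\fh^*_\C$, so that $z$ acts on a section of highest
weight $\gL$ by $z(\gL+\rho)$. It acts on $\cP(\tau)$ by transposition.

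Fix $\tau_0,\tau_1$, and let $\tau$ stand for either of them. Let $M$ be
the centralizer of $\fa$ in $K$. For an $M$-type $\sigma$ in
$\tau_0\oplus\tau_1$, let $\gL_\sigma\in\fh_m^*$ represent its
infinitesimal character, and put
$$\cX=\textstyle\bigcup_\sigma\tW_\fa(\gL_\sigma+\fa_\C^*).$$

Let $N_0\subset U_\C$ be the unipotent group of the positive restricted
roots. For $\gl\in\fa_\C^*$ and $v\in V_\tau$, the formula
$$e_{\gl,v}(n\exp(A)k)=e^{(\rho-\gl)(A)}\tau(k)^{-1}v
\qquad(n\in N_0,\ A\in\fa_\C,\ k\in K_\C)$$
defines a holomorphic section on a fixed neighborhood of $o$. The
{\it Fourier transform} of $a\in\cP(\tau)$ is
$$\hat a(\gl)\in L^2(K,V_\tau^*),\qquad
\hat a(\gl)(k)(v)=a(k\cdot e_{\gl,v}).$$
We write $\hat a_\sigma(\gl)$ for its restriction to vectors $v$ of
type $\sigma$. On this component $z\in Z$ acts by $z(\gL_\sigma+\gl)$.

\begin{lemma}\label{l:basic}
The function $\hat a$ is a polynomial whose degree is the order of $a$;
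in particular $a\mapsto\hat a$ is injective. Moreover
$\|\hat a_\sigma(\gl)\|=\|\hat a_{w\sigma}(w\gl)\|$ for
$\gl\in i\fa^*$ and $w\in W$.
\end{lemma}

\begin{proof}
Up to an invertible factor, the top term of $\hat a(\gl)(k)$ is the
symbol of $a$ at $\Ad(k)\gl$. Since $\Ad(K)\fa=i\fq$, the first claim
follows. For the second, regard $a$ as a distribution on the
noncompact dual $G/K$. Then $\|\hat a_\sigma(\gl)\|^2$ is the value of
$a\otimes\bar a$ on the kernel
$\sum_v\int_K(k\cdot e_{\gl,v})(x)\otimes
\overline{(k\cdot e_{\gl,v})(y)}\,dk$, where $v$ runs through an
orthonormal basis of the vectors of type $\sigma$. This kernel is
$\dim\sigma$ times the $\tau$-spherical function of the unitary
principal series with parameters $(\sigma,\gl)$. The class of that
representation is unchanged by $W$.
\end{proof}

The next lemma is an estimate of Paley--Wiener type, uniform over all
$K$-types. Put
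$|a|_n=\sup\{\|\hat a(\gl)\|\mid\gl\in i\fa^*,\ |\gl|\le n\}$.

\begin{lemma}\label{l:PW}
For each neighborhood $B$ of $o$ in $X_\C$ there is $C$ such that
$$|a(f)|\le C^n|a|_n\sup\nolimits_B|f|$$
for all $n\ge1$, all $a\in\cP_n(\tau)$ and all holomorphic sections $f$
on $B$.
\end{lemma}

\begin{proof}
Let $\sup_B|f|=1$. Choose $U$-finite functions that form coordinates
centered at $o$, and $U$-finite sections that form a frame there. We may
replace $f$ by its Taylor polynomial of degree $n$ with respect to
these. That polynomial is bounded by $C^n$ on $X$, and its highest
weights satisfy $|\gL|\le Cn$. By the Peter--Weyl theorem it is enough
to consider $f(g)=\eta(\pi(g^{-1})v)$, where $(\pi,V)$ is irreducible of
such a highest weight, $\eta\colon V\to V_\tau$ is a $K$-map, and
$\|\eta\|=\|v\|=1$.

We claim that $v=\int_K\pi(k)\phi(k)\,dk$ for some
$\phi\in L^2(K,V^{N_0})$ with $\|\phi\|\le C^n$. Granting this,
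$f=\int_Kk\cdot e_{\gl,\eta\phi(k)}\,dk$ with $\gl=(\gL+\rho)|_\fa$.
Hence $|a(f)|\le C^n\|\hat a(\gl)\|$. Since $\hat a$ has degree at most
$n$ and $|\gl|\le Cn$, we have $\|\hat a(\gl)\|\le C^n|a|_n$, and the
lemma follows.

By duality, the claim says that $\|v'\|\le C^n\|F\|_{L^2(K)}$ for
$v'\in V^*$, where $F(g)=v'\circ\pi(g)|_{V^{N_0}}$. Let
$\|F\|_{L^2(K)}=1$. The $K$-types of $F$ have size $O(n)$, so
$|F|\le C^n$ near $e$ in $K_\C$. As $F(k\exp(A)n_0)=e^{\gL(A)}F(k)$,
the same holds near $e$ in $U_\C$. Write $U$ as a product of finitely
many circle subgroups. Then $F$ becomes a trigonometric polynomial of
degree $O(n)$ that is bounded by $C^n$ on a fixed open set, and hence
everywhere with a larger $C$. Schur's orthogonality relations now give
$\|v'\|\le C^n$.
\end{proof}

\section{The horospherical transform}
\label{s:descent}

Let $H\in\fa$ be positive on one simple restricted root and zero on the
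others. Let $L$ be its centralizer in $U$, let $\Delta(\fn)$ be the
set of roots that are positive on $H$, and let $N=\exp\fn\subset U_\C$
be the corresponding unipotent group. We index the finitely many
choices by $P=L_\C N$. Put $K_L=K\cap L$, $\fq_L=\fq\cap\fl$ and
$X_L=L/K_L\subset X$. The induction hypothesis will apply to $X_L$.

The set $NL_\C K_\C$ is Zariski open in $U_\C$. A holomorphic section
$\psi$ near $o$ on the complexification of $X_L$ has the $N$-invariant
extension
$$\tilde\psi(nlk)=\tau(k)^{-1}\psi(l).$$
For each invariant operator $D$ there is an $L$-invariant operator
$D_L$ on $X_L$ with $D\tilde\psi=(D_L\psi)^\sim$. Let $\tW_L$ be the
Weyl group of $L$, and $Z_L$ the algebra of $\tW_L$-invariant
polynomials on $\fh_\C^*$. We let $z\in Z_L$ act as the central element
of $\cU(\fl_\C)$ with eigenvalue $z(\gL+\rho)$ on the highest weight
$\gL$. Then $z\tilde\psi=(z\psi)^\sim$ for $z\in Z$.

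Let $\cP^L(\tau)$ be the analogue of $\cP(\tau)$ for $X_L$, and let
$r\colon\cP(\tau)\to\cP^L(\tau)$ be the transpose of
$\psi\mapsto\tilde\psi$. Let $I(\tau)$ be the space of $K$-finite maps
$\chi\colon K\to\cP^L(\tau)$ with $\chi(km)=m^{-1}\chi(k)$ for
$m\in K_L$. This is the $(\fg,K)$-module parabolically induced, without
normalization, from $\cP^L(\tau)$. The algebra $Z_L$ and the
transposes $d_L$ act on values and commute with $(\fg,K)$. The
{\it horospherical transform}
$$a\mapsto a^P,\qquad a^P(k)=r(k^{-1}a),$$
is a $Z$-linear $(\fg,K)$-map $\cP(\tau)\to I(\tau)$, and
$(da)^P=d_La^P$. Put
$$I_0=Z_L\cdot\cP(\tau)^P\subset I(\tau).$$
We define $\hat\chi(\gl)(k)(v)=\chi(k)(e_{\gl,v}|_{X_L})$. Then
$\widehat{a^P}=\hat a$, and $z\in Z_L$ acts on $\hat\chi_\sigma(\gl)$
by $z(\gL_\sigma+\gl)$.

\begin{defi}
Let $\varpi(\gL)=\prod_{\beta\in\Delta(\fn)}\langle\gL,\beta\rangle$.
An element $z\in Z_L$ is {\it elliptic} if its top homogeneous part
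agrees on $\fa^*$ with a nonzero multiple of a power of $\varpi$.
\end{defi}

Products of elliptic elements are elliptic. Suppose that $\gL$ stays
within a bounded distance of $\fa_\C^*$, and that
$|\langle\gL,\beta\rangle|\ge\epsilon|\gL|$ for all
$\beta\in\Delta(\fn)$ and a fixed $\epsilon>0$. Then an elliptic $z$
satisfies
\begin{equation}\label{e:ell}
|z(\gL)|\ge c|\gL|^{\deg z}\qquad\text{for $|\gL|$ large.}
\end{equation}

\begin{lemma}\label{l:fixed}
For each $\gamma$ there is an elliptic $z$ with
$zI(\tau)_\gamma\subset I_0$.
\end{lemma}

\begin{proof}
Filter $I(\tau)$ by order. Its symbols are the $K_L$-equivariant
$V_\tau^*$-valued functions of $(k,y)\in K\times\fq_L$ that are
$K$-finite in $k$ and polynomial in $y$. If $a$ has symbol $s$, then
$a^P$ gives the symbol $k^{-1}\cdot s(\Ad(k)y)$. These symbols generate
$\gr I(\tau)$ over the algebra $\C[K/K_L]$ of $K$-finite functions.
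That algebra is generated by the coordinates of $\Ad(k)H$.

Let $p_i$ be basic invariant polynomials on $\fg$. Their Jacobian with
respect to basic invariants of $\fl_\C$ is a nonzero multiple of
$\varpi$, viewed as an invariant on $\fl_\C$. The function
$\langle H,\cdot\rangle$ is $L$-invariant, so Cramer's rule gives
$\varpi(y)H=\sum c_i(y)\nabla p_i(y)$ on $\fl_\C$, with $L$-invariant
polynomials $c_i$. Therefore
$$\varpi(y)\Ad(k)H=\textstyle\sum_ic_i(y)\nabla p_i(\Ad(k)y).$$
It follows that every symbol, multiplied by a power of $\varpi$, lies
in $\gr I_0$.

The module $\gr I(\tau)_\gamma$ is finitely generated over the
$K_L$-invariant polynomials on $\fq_L$, hence over $\gr Z_L$. Let
$\chi_i$, of orders $o_i$, have symbols that generate it. For some $s$
we obtain $\varpi^s\chi_i\equiv\sum_jc_{ij}\chi_j$ modulo $I_0$, with
$c_{ij}\in Z_L$ of degree less than $\deg\varpi^s+o_i-o_j$. Take
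$z=\det(\varpi^s\delta_{ij}-c_{ij})$.
\end{proof}

We need to know how $z$ depends on $\gamma$. The following fact from
invariant theory is used.

\begin{lemma}\label{l:linear}
Let a connected compact group act locally finitely on a finitely
generated commutative algebra $B$, and compatibly on a finitely
generated $B$-module $B'$. Define degrees by means of finite
dimensional invariant generating subspaces. Then $B'_\gamma$ is
generated over the invariants of $B$ by elements of degree at most
$C(1+|\gamma|)$.
\end{lemma}

\begin{proof}
The highest weight vectors of $B$ span a finitely generated algebra,
and those of $B'$ span a finitely generated module over it (see
\cite{Gr}). Choose generators $x_i$ and $y_j$ that are weight vectors,
and let $\xi_i$ be the weight of $x_i$. If $x^\alpha y_j$ is of type
$\gamma$, then $|\sum\alpha_i\xi_i|\le C(1+|\gamma|)$. By Hoffman's
bound for linear inequalities \cite{Hof}, there is a real vector
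$\alpha'$ with $0\le\alpha'\le\alpha$, $\sum\alpha_i'\xi_i=0$ and
$|\alpha-\alpha'|\le C(1+|\gamma|)$. Expand $\alpha'$ in integral
generators of the cone $\{\alpha'\ge0\mid\sum\alpha_i'\xi_i=0\}$ and
round the coefficients down. Then $\alpha'$ is integral with the same
properties, and $x^{\alpha'}$ is invariant.
\end{proof}

Let $\mu=2\sum_{\beta\in\Delta(\fn)}\beta\in\fa^*$. It defines a
character $e^\mu$ of $L$ that is trivial on $K_L$, and
$\langle\mu,\beta\rangle>0$ for $\beta\in\Delta(\fn)$.

\begin{prop}\label{p:b}
There are an elliptic $b\in Z_L$ and a constant $C_1$ such that
$$Q_T(\gL)=\prod_{0\le j<T}b(\gL-j\mu)$$
satisfies $Q_TI(\tau)_\gamma\subset I_0$ whenever
$T\ge C_1(1+|\gamma|)$.
\end{prop}

\begin{proof}
Let $V$ be the symmetric square of $\bigwedge^{\dim\fn}\fg$, and let
$v\in V$ be the square of a generator of $\bigwedge^{\dim\fn}\fn$,
chosen real for the real form $\fk+i\fq$. Then $P$ acts on $v$ by
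$e^\mu$, and the stabilizer of $v$ in $K$ is $K_L$. Let $\mathcal V$ be
the space of functions $k\mapsto\xi(kv)$, $\xi\in V^*$. It is stable
under conjugation and separates the points of $K/K_L$. It contains the
constants, because a $K$-invariant inner product defines an invariant
$\xi$ with $\xi(v)\ne0$. So $\mathcal V$ generates $\C[K/K_L]$.

Let $\kappa$ be the automorphism of $\cP^L(\tau)$ transposed to
multiplication by $e^\mu$. It preserves order, and
$\kappa z=z(\,\cdot-\mu)\kappa$ for $z\in Z_L$. The map
$\xi\otimes a\mapsto\xi(v)\,\kappa r(a)$ commutes with $\fl+\fn$ and
$K_L$. By Frobenius reciprocity, $\mathcal V\kappa\cP(\tau)^P$ is the
image of a $(\fg,K)$-map defined on $V^*\otimes\cP(\tau)$. It is
therefore generated by finitely many $K$-types.

Put $I_T=(\mathcal V\kappa)^TI_0$. Lemma \ref{l:fixed} now gives an
elliptic $b$, which we may take common to $\tau_0$ and $\tau_1$, with
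$bI_1\subset I_0$. Applying $(\mathcal V\kappa)^j$ we find
$b(\,\cdot-j\mu)I_{j+1}\subset I_j$. Hence $Q_TI_T\subset I_0$.

It remains to see that $I(\tau)_\gamma\subset I_T$. Apply Lemma
\ref{l:linear} to $\gr\cP^L(\tau)$ and the identity component of $K_L$.
It shows that $I(\tau)_\gamma$ is generated over $Z_L$ by elements
$\chi$ of order at most $s$, where $s\le C(1+|\gamma|)$. Let
$\iota\colon\cP^L(\tau)\to\cP(\tau)$ be the transpose of restriction to
$X_L$, so that $r\iota=1$. The function $k\cdot\iota\kappa^{-T}\chi(k)$
is right $K_L$-invariant with values in $\cP_s(\tau)$. Write it as
$\sum\phi_i(k)a_i$, with $a_i$ a basis of that space. The $K$-types of
the $\phi_i$ have size at most $C(1+|\gamma|)$. By Lemma
\ref{l:linear}, applied to $\C[K/K_L]$, we have $\phi_i\in\mathcal V^T$
if $C_1$ is large. Thus $\chi=\sum\phi_i\kappa^Ta_i^P\in I_T$.
\end{proof}

\section{Construction of a partial inverse}
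\label{s:inverse}

For $m\in Z_L$ define $\tr m\in Z$ by
$(\tr m)(\gL)=\sum_{w\in\tW_L\backslash\tW}m(w\gL)$.

\begin{lemma}\label{l:trace}
{\rm (a)} There are finitely many $z_i,z_i'\in Z_L$ such that
$\sum z_i'\tr(z_im)=\varpi m$ for all $m\in Z_L$.

{\rm (b)} There is an elliptic $p$ that vanishes on $w\cX$ for all
$w\notin\tW_L\tW_\fa$.
\end{lemma}

\begin{proof}
(a) Express the basic invariants of $\tW$ as polynomials $p_i(y)$ in
those of $\tW_L$, and write
$p_i(y)-p_i(y')=\sum_jB_{ij}(y,y')(y_j-y_j')$. The determinant of $B$
vanishes where $y\ne y'$ and all $p_i(y)=p_i(y')$. On the diagonal it is
a nonzero multiple of $\varpi$. Normalize it and expand it as
$\sum z_i'(y)z_i(y')$.

(b) Suppose $x\in\fa^*\cap w\fa^*$ and $\varpi(x)\ne0$. Then
$w^{-1}x=w_1x$ for some $w_1\in\tW_\fa$. The stabilizer of $x$ is
generated by reflections, so it lies in $\tW_L$. Thus
$w\in\tW_L\tW_\fa$. Let $\mathcal Y$ be the union of the spaces
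$w\fa_\C^*$ for all other $w$. It is $\tW_L$-invariant, and we have
shown that $\varpi$ vanishes on $\mathcal Y\cap\tW_L\fa_\C^*$. By the
Nullstellensatz and averaging, there is a homogeneous $p_0\in Z_L$ that
vanishes on $\mathcal Y$ and equals a power of $\varpi$ on $\fa^*$.
Let $p$ be the product of the $p_0(\,\cdot-w\gL_\sigma)$ over all
$w\in\tW$ and all $\sigma$.
\end{proof}

\begin{prop}\label{p:J}
Let $T\ge C_1(1+|\gamma|)$. For $\chi\in I(\tau)_\gamma$ write
$Q_T\chi=\sum m_ja_j^P$ with $m_j\in Z_L$ and $a_j\in\cP(\tau)_\gamma$,
and put
$$J\chi=\textstyle\sum_j\tr(pm_j)\,a_j.$$
This defines a linear map $J\colon I(\tau)_\gamma\to\cP(\tau)_\gamma$
with the following properties.

{\rm (a)} $dJ=Jd_L$ for every invariant operator $D$ from $\tau_0$ to
$\tau_1$.

{\rm (b)} $J(ma^P)=\tr(mpQ_T)\,a$ for $m\in Z_L$ and
$a\in\cP(\tau)_\gamma$.

{\rm (c)} $\sum_iz_i'\,(J(z_i\chi))^P=\varpi pQ_T\chi$.

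{\rm (d)} $\|\widehat{J\chi}(\gl)\|\le
C\sum_{w\in W}\|(pQ_T\chi)^\wedge(w\gl)\|$ for $\gl\in i\fa^*$, with
$C$ independent of $\gamma$ and $T$.
\end{prop}

\begin{proof}
By Lemma \ref{l:trace}(b), only the cosets that meet $\tW_\fa$
contribute to the trace at $\gL_\sigma+\gl$. Hence
$$\widehat{J\chi}_\sigma(\gl)=\sum_w\sum_j
(pm_j)(\gL_{w\sigma}+w\gl)\,\hat a_{j,\sigma}(\gl),$$
where $w$ runs through a subset of $W$. Fix $w$ and $\gl\in i\fa^*$, and
apply Lemma \ref{l:basic} to the linear combination of the $a_j$ with
these constant coefficients. It shows that the inner sum has the same
norm as $(pQ_T\chi)^\wedge_{w\sigma}(w\gl)$. This proves (d). Since the
Fourier transform is injective, it also proves that $J\chi$ does not
depend on the chosen expression. The other properties are immediate
from the definition and Lemma \ref{l:trace}(a).
\end{proof}

The operator $D'_L$ need not be a compatibility operator for $D_L$. It
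is one up to an elliptic factor, which does not involve the flat
variables.

\begin{cor}\label{c:comp}
Let $D$ be an invariant operator on $X\times Y$, and let $E$ be a
compatibility operator for $D_L$. Then $zE=E'D'_L$ for some elliptic
$z\in Z_L$ and some invariant operator $E'$ on $X_L\times Y$.
\end{cor}

\begin{proof}
The module $\ker d_L\subset\cP^L(\tau_1)\otimes\cQ$ is finitely
generated. By Frobenius reciprocity it is generated by the values
$\chi(e)$ of finitely many $K$-isotypic $\chi\in I(\tau_1)\otimes\cQ$
with $d_L\chi=0$. Fix $T$ large enough for all of these. By (a) we have
$J(z_i\chi)\in\ker d=\im d'$. By (c) it follows that $z=\varpi pQ_T$
maps $\ker d_L$ into $\im d'_L$. Projectivity yields $E'$.
\end{proof}

\section{The theorem of Skoda}
\label{s:Skoda}

We use the following case of Skoda's division theorem (\cite{Sk},
Th.\ 1). Let $G=(G_1,\dots,G_s)$ and $F$ be entire on $\C^l$, and let
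$\phi$ be plurisubharmonic. If the integral on the right below is
finite, then $F=\sum h_iG_i$ with entire functions $h_i$ such that
\begin{equation}\label{e:Skoda}
\int|h|^2|G|^{-4l}e^{-\phi}\le2\int|F|^2|G|^{-4l-2}e^{-\phi}.
\end{equation}
It allows us to combine the maps $J$ of the different $P$. The
dependence of $L,p,Q_T$ and $\tr$ on $P$ is suppressed.

\begin{prop}\label{p:Bezout}
There is a finite set of elements $q\in Z$, generating an ideal of
finite codimension, with the following property. For each such $q$ and
all large $T$ there are $m_{P,T}\in Z_L$ such that
$\sum_P\tr(m_{P,T}\,pQ_T)=q$ on $\cX$, and
\begin{equation}\label{e:mbound}
|(m_{P,T}\,pQ_T)(\gL)|\le C^T(1+|\gL|/T)^{CT},\qquad\gL\in\fh_\C^*.
\end{equation}
\end{prop}

\begin{proof}
Let $G$ consist of the polynomials $T^{-T\deg b}\tr(z_ipQ_T)$, for all
$P$ and $i$, together with fixed generators of the ideal of $\tW\cX$.
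Both $|G|$ and $T^{-T\deg b}|pQ_T|$ are bounded by an expression as on
the right of (\ref{e:mbound}). We seek a lower bound for $|G(\gL)|$.
If $\gL$ has distance at least $1$ from $\tW\cX$, which is a finite
union of affine spaces, then $|G(\gL)|\ge c(1+|\gL|)^{-C}$. In all
cases Lemma \ref{l:trace}(a) gives
\begin{equation}\label{e:lower}
|G(\gL)|\ge c(1+|\gL|)^{-C}\,T^{-T\deg b}\,|(\varpi pQ_T)(w\gL)|
\end{equation}
for every $P$ and every $w\in\tW$.

Suppose that the distance is less than $1$ and that $|\gL|\ge C_0$,
where $C_0$ is large. After conjugation, $\gL$ is within a bounded
distance of some $\gl\in\fa_\C^*$. Let $x$ be the longer of
$\operatorname{Re}\gl$ and $\operatorname{Im}\gl$. Conjugating by
$\tW_\fa$, we may assume that $-x$ is dominant. Choose $P$ by the
simple restricted root that is largest on $-x$. Then
$\langle x,\beta\rangle\le-c|\gL|$ for $\beta\in\Delta(\fn)$. Whether
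$x$ is the real or the imaginary part, it follows that
$$|\langle\gL-j\mu,\beta\rangle|\ge c(|\gL|+j),\qquad j\ge0.$$
By (\ref{e:ell}) we obtain
$|(\varpi pQ_T)(\gL)|\ge c^T(T!)^{\deg b}$ for all $T\ge1$.

Next, (\ref{e:ell}) gives $T_0$ such that
$|b(\gL-j\mu)|\ge cj^{\deg b}$ for all $P$, all $j\ge T_0$ and all
$|\gL|\le C_0$. Consider the ideal of polynomials generated by the
ideal of $\tW\cX$ and by the $\tW$-conjugates of $\varpi pQ_{T_0}$, for
all $P$. By the preceding paragraph its zero set is bounded, hence
finite. So its intersection with $Z$ has finite codimension. Let $q_0$
run through generators of this intersection. On the ball
$|\gL|\le C_0$, the function $|q_0|$ is dominated by the sum of the
moduli of the generators of the ideal. With (\ref{e:lower}) we conclude
that for $T\ge T_0$ and all $\gL$,
$$|G(\gL)|\ge C^{-T}(1+|\gL|)^{-C}|q_0(\gL)|.$$

Apply (\ref{e:Skoda}) with $l=\dim\fh$, $F=q=q_0^{2l+1}$, and $\phi$ a
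large fixed multiple of $\log(1+|\gL|^2)$. The right side is at most
$C^T$. By the mean value inequality,
$|h(\gL)|\le C^T(1+|\gL|/T)^{CT}$, so the components of $h$ are
polynomials. Average the identity $q=\sum h_iG_i$ over $\tW$. On $\cX$
we get $q=\sum_{P,i}h_{P,i}T^{-T\deg b}\tr(z_ipQ_T)$, with
$h_{P,i}\in Z$ obeying the same bound. Take
$m_{P,T}=T^{-T\deg b}\sum_ih_{P,i}z_i$.
\end{proof}

\section{Partially holomorphic data}
\label{s:hol}

In this section we prove Theorem \ref{t:hol}. We assume it for all
$X_L$ and all $Y$.

\begin{lemma}\label{l:kill}
Let $X$ have positive rank, and let $q$ be as in Proposition
\ref{p:Bezout}. If $f\in\cA(\tau_1)$ and $D'f=0$, then
$qf\in D\cA(\tau_0)$.
\end{lemma}

\begin{proof}
For each $\gamma$ let $T$ be the least integer allowed in Propositions
\ref{p:J} and \ref{p:Bezout}. Define $S_P\colon I(\tau)\to\cP(\tau)$ by
$S_P\chi=J(m_{P,T}\chi)$ on $I(\tau)_\gamma$, and extend it
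$\cQ$-linearly. Then
\begin{equation}\label{e:S}
dS_P=S_Pd_L,\qquad\textstyle\sum_PS_Pa^P=qa.
\end{equation}
If $\chi\in I(\tau)_\gamma$ has order $s$, then Proposition
\ref{p:J}(d), Lemma \ref{l:basic} and (\ref{e:mbound}) show that
\begin{equation}\label{e:Sbound}
S_P\chi\in\cP_n(\tau),\qquad|S_P\chi|_n\le C^n|\chi|_n,
\end{equation}
for an integer $n$ with $T\le n\le C(1+s+|\gamma|)$.

Let $\epsilon_\nu$ be an orthonormal basis of $L^2(K)$, with
$\epsilon_\nu$ a matrix coefficient of left type $\gamma_\nu$. For
$a\in\cP^L(\tau_1)$ let $\chi_{\nu,a}\in I(\tau_1)$ be the average of
$\epsilon_\nu\otimes a$ over $K_L$. For $y\in Y$ near $0$, define a
formal section $\phi_\nu(\cdot,y)$ at $o\in X_L$ by
$$a(\phi_\nu(\cdot,y))=(S_P\chi_{\nu,a})(f(\cdot,y)).$$
If $a$ is a partial derivative $\partial^\alpha$ of a component, in
fixed coordinates, then Cauchy's inequality for the sections $e_{\gl,v}$
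gives $|\chi_{\nu,a}|_n\le\alpha!\,C^{|\alpha|+n}$. By
(\ref{e:Sbound}) and Lemma \ref{l:PW},
$$|\partial^\alpha\phi_\nu(o,y)|\le
\alpha!\,C^{1+|\alpha|+|\gamma_\nu|}\sup\nolimits_B|f(\cdot,y)|,$$
where $B$ is a neighborhood on which $f$ is bounded. The same holds
for the derivatives in $y$. Thus the $\phi_\nu$ converge on a common
neighborhood, where they are partially holomorphic and
$O(C^{|\gamma_\nu|})$ with all derivatives.

By (\ref{e:S}), $S_P$ maps $\ker d_L$ into $\ker d$. Hence $\ker d_L$
annihilates $\phi_\nu$ at every point $(o,y)$. By analyticity,
$\phi_\nu$ satisfies the compatibility conditions of $D_L$. The
sequence $(2C)^{-|\gamma_\nu|}\phi_\nu$ is rapidly decreasing. So the
induction hypothesis and Lemma \ref{l:lift} give solutions of
$D_L\psi_\nu=\phi_\nu$ on a common neighborhood, with bounds of the
same exponential form. Put
$$u_P=\sum_\nu\int_K\overline{\epsilon_\nu(k)}\;
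k\cdot\tilde\psi_\nu\,dk.$$
The term with index $\nu$ is $O(C^{|\gamma_\nu|})$ on a fixed
neighborhood. It is $K$-isotypic, and therefore vanishes at $o$ to order
at least $c|\gamma_\nu|-C$. By the Schwarz lemma the series converges
on a smaller neighborhood, so $u_P\in\cA(\tau_0)$. By construction
$a(Du_P)=(S_Pa^P)(f)$ for all $a\in\cP(\tau_1)$. Hence
$D\sum_Pu_P=qf$ by (\ref{e:S}).
\end{proof}

Let $\cM$ be a finitely generated module for $(\fg,K)$ and $\cQ$.
Resolve it by modules $\cP(\tau_i)\otimes\cQ$, and let $H^i(\cM)$ be the
cohomology of the transposed complex $\cA(\tau_\bullet)$. By
projectivity these are contravariant functors with long exact
sequences. Call $\cM$ {\it acyclic} if $H^i(\cM)=0$ for all $i>0$.
Theorem \ref{t:hol} says that every $\cM$ is acyclic.

\begin{lemma}\label{l:base}
If $\cM$ is annihilated by an ideal of finite codimension in $Z$, then
it is acyclic.
\end{lemma}

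\begin{proof}
A finitely generated $Z$-finite $(\fg,K)$-module has finite length
(see \cite{Wal}, Ch.\ 3 and 4). So $\cM$ is a quotient of
$\cM_0\otimes\cQ$ with $\cM_0$ of finite length. By Schur's lemma it has
a finite filtration with quotients $\cM_1\otimes\cM_2$, where $\cM_1$ is
a simple $(\fg,K)$-module and $\cM_2$ is a finitely generated
$\cQ$-module. It suffices to treat such a product, and we use the
tensor product of resolutions of the two factors.

The complex of $\cM_1$ on $X$ is formally exact, with analytic
coefficients. By homogeneity all prolongations of its operators, and
their projections to lower jets, have constant rank. A complex with
these properties is exact on analytic germs (see \cite{Gold},
\cite{Sp}). By Lemma \ref{l:lift} it stays exact in positive degrees
with parameters in $Y$.

We are left with the complex of $\cM_2$ on $Y$, with values in the
holomorphic solutions of the first complex. On convex sets, the scalar
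complex of $\cM_2$ is exact in positive degrees by the Euclidean
theorem (\cite{Hor}, Thm.\ 7.6.13), applied with the Cauchy--Riemann
equations in $\zeta$ adjoined. This exactness is preserved by the
completed tensor product with a nuclear Fr\'echet space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hol}]
If $X$ is a point, Lemma \ref{l:base} applies to every $\cM$.
Otherwise, suppose that some module is not acyclic, and choose one,
$\cM$, whose annihilator $\mathfrak j$ in $Z$ is maximal. By Lemma
\ref{l:base}, $\mathfrak j$ has infinite codimension. Fix $i>0$. Lemma
\ref{l:kill}, applied to the operator from $\tau_{i-1}$ to $\tau_i$,
gives $q\in Z\setminus\mathfrak j$ with $qH^i(\cM)=0$.

The kernel and cokernel of $q$ on $\cM$ have larger annihilators, so
they are acyclic. The long exact sequences show that both maps in
$H^i(\cM)\to H^i(q\cM)\to H^i(\cM)$ are onto. Their composite is $q$.
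Hence $H^i(\cM)=0$ for every $i>0$, a contradiction.
\end{proof}

\section{Construction of beams}
\label{s:beams}

We begin with a partition of unity on the weight lattice. Let
$$\mathcal C_P(\epsilon)=\{\gL\in\fh^*\mid
\forall\beta\in\Delta(\fn):\langle\gL,\beta\rangle\ge\epsilon|\gL|\}.$$
This is a convex $\tW_L$-invariant cone. Fix $\epsilon>0$ such that the
cones $\mathcal C_P(2\epsilon)$ cover the closed positive chamber
$\fa^*_+$. For $\gL\in\fh^*$ with dominant conjugate $\gL^+$, let
$P(\gL)$ be the first $P$, in a fixed order, that maximizes
$\min_{\beta\in\Delta(\fn)}\langle\gL^+,\beta\rangle$. The sets
$$\Gamma_P=\{\gL\in\mathcal C_P(\epsilon)\mid P(\gL)=P\}$$
are $\tW_L$-invariant and disjoint, and they cover a conic neighborhood
of $\fa_+^*\setminus\{0\}$ in $\fh^*$.

Let $\varphi$ be a $\tW$-invariant probability measure on the weight
lattice, whose support is finite, contains $0$ and generates the
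lattice. Then $\Phi=\sum\varphi(\nu)e^\nu$ has modulus less than $1$ on
the maximal torus, except at $e$. From now on we replace $\mu$ by a
multiple such that $\mu+\supp\varphi\subset\mathcal C_P(0)$. Let $R$ be
a large constant, and put
$$\Sigma_n=\{\gL\in\mathcal C_P(\epsilon/2)\mid Rn/2\le|\gL|\le4Rn\}.$$

\begin{defi}
A {\it window of size $n$} for $P$ is a function $w=g*\varphi^{*n}$ on
the weight lattice, where $g$ is $\tW_L$-invariant, supported in
$\Sigma_n$, and $|g|\le1$.
\end{defi}

These are discrete versions of Ehrenpreis' cutoff functions.
Convolution by $\varphi^{*n}$ moves supports by at most $Cn$, with $C$
independent of $R$. So for large $R$, every $\nu\in\supp w$ has length
comparable to $n$ and satisfies
\begin{equation}\label{e:supp}
\nu\in\mathcal C_P(\epsilon/4),\qquad\nu-\rho-2n\mu\in\mathcal C_P(0).
\end{equation}

Let $n$ run through the powers of $2$. Write $1_s$ for the indicator
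function of the ball of radius $s$, and put
$$g_n=1_{2Rn}*\varphi^{*n}-1_{Rn},\qquad
w_{P,n}=(g_n1_{\Gamma_P})*\varphi^{*n},\qquad
w'_{P,n}=1_{\Sigma_n}*\varphi^{*n}.$$
For large $R$ the function $g_n$ is supported in
$Rn\le|\gL|\le3Rn$. Thus $w_{P,n}$ and $w'_{P,n}$ are windows, and
$w'_{P,n}=1$ on $\supp w_{P,n}$. Moreover, on a given bounded
neighborhood of $\fa_+^*$ we have
$\sum_Pw_{P,n}=1_{2Rn}*\varphi^{*2n}-1_{Rn}*\varphi^{*n}$. The sum over
$n$ telescopes, and there
\begin{equation}\label{e:part}
1_R*\varphi+\textstyle\sum_{P,n}w_{P,n}=1.
\end{equation}
If $\gL$ is the highest weight of a representation in the sections of
$\tau$, then $\gL+\rho$ lies in $\cX$ and its restriction to $\fa$ is
dominant. We take $R$ so large that (\ref{e:part}) holds at all these
points.

For dominant $\gL$, let $\pi_\gL$ be the representation of $U$ with this
highest weight, of dimension $d_\gL$. Let $\Pi_\gL$ be the orthogonal
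projection onto its $N$-fixed vectors. These carry the representation
$\pi^L_\gL$ of $L$ with highest weight $\gL$; denote its dimension by
$d_\gL^L$ and its character by $\chi_\gL^L$. If
$g\in\theta(N)\,l\,N$ with $l\in L_\C$, then
\begin{equation}\label{e:Gauss}
\Pi_\gL\pi_\gL(g)\Pi_\gL=\pi_\gL^L(l),
\end{equation}
and this operator has norm at most $1$ when $g\in U$.

A $\tW_L$-invariant trigonometric polynomial $F$ with exponents in
$\mathcal C_P(0)$ is a linear combination of the $\chi^L_\gL$ with
$\gL$ dominant. Let $F^\natural$ be the same combination of the
functions $\operatorname{Trace}(\Pi_\gL\pi_\gL(g))$ on $U$. On the dense
set where (\ref{e:Gauss}) applies we have $F^\natural(g)=F(l)$. Hence
$F\mapsto F^\natural$ is multiplicative. Each exponential in $F(l)$ is
an eigenvalue of one of the contractions (\ref{e:Gauss}), so
$|F^\natural|$ is at most the sum $\|F\|_1$ of the moduli of the
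coefficients. The function $(e^\mu)^\natural$ is the matrix coefficient
of a unit highest weight vector. It has modulus $1$ exactly on $L$, and
its holomorphic extension is nonzero exactly on $\theta(N)L_\C N$.

\begin{lemma}\label{l:kernel}
For a window $w$ of size $n$, put
$k_w=\sum_\gL w(\gL+\rho)\,d^L_\gL\chi^L_\gL$. Then
$|k_w^\natural|\le Cn^C$ on $U$, and $|k_w^\natural|\le Ce^{-cn}$ outside
any given neighborhood of $e$. In particular this holds for
$k_w=k_w^\natural|_L$.
\end{lemma}

\begin{proof}
Let $\delta_L=\sum_{s\in\tW_L}\det(s)e^{s\rho}$, and let $\varpi_L$ be
the skew polynomial with $d_\gL^L=\varpi_L(\gL+\rho)$, say of degree
$j$. We may assume $n>j$. By Weyl's character formula,
$$\delta_Lk_w=\sum_\nu w(\nu)\varpi_L(\nu)e^\nu
=\partial(\varpi_L)\Big(\Phi^n\sum_\nu g(\nu)e^\nu\Big).$$
By Leibniz' rule this is $\Phi^{n-j}$ times a skew trigonometric
polynomial, which is divisible by $\delta_L$. Thus $k_w=\Phi^{n-j}F_1$,
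where $F_1$ is $\tW_L$-invariant and $\|F_1\|_1\le Cn^C$. The exponents
of $F_1$ lie within a bounded distance of the convex hull of $\Sigma_n$.
For large $R$, those of $F_2=e^{-2(n-j)\mu}F_1$ lie in
$\mathcal C_P(0)$, and
$$k_w^\natural=\big((e^\mu)^\natural(e^\mu\Phi)^\natural\big)^{n-j}
F_2^\natural.$$
Both factors in the bracket have modulus at most $1$. The first has
modulus less than $1$ off $L$, and the second on $L\setminus\{e\}$.
\end{proof}

For a section $f$ on $X$ with isotypic components $f_\gL$, define
\begin{equation}\label{e:B}
B_wf=\sum_\gL w(\gL+\rho)\frac{d_\gL}{d_\gL^L}\,\Pi_\gL f_\gL
=z_0\int_Uk_w^\natural(g^{-1})\,g\cdot f\,dg.
\end{equation}
Here $z_0\in Z_L$ is the multiple of $\varpi^2$ with
$z_0(\gL+\rho)=(d_\gL/d^L_\gL)^2$, acting by left derivatives. The
operator $B_w$ commutes with $L$ and with all invariant differential
operators, and its values are $N$-invariant. Schur's lemma gives
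\begin{equation}\label{e:rep}
\int_Ug\cdot B_w(g^{-1}\cdot f)\,dg=\sum_\gL w(\gL+\rho)f_\gL.
\end{equation}
The next lemma shows that $B_wf$ is concentrated along $X_L$.

\begin{lemma}\label{l:beam}
Let $\psi$ be a section on $X_L$ whose highest weights $\gL$ satisfy
$\gL+\rho\in\supp w$, for a window $w$ of size $n$. On the dense open
subset of $X$ where $\tilde\psi$ is defined,
$$|\tilde\psi|\le Cn^C\vartheta^{\,n-C}\|\psi\|_{L^2}.$$
Here $\vartheta$ is a fixed continuous function on $X$, with
$0\le\vartheta\le1$ and $\vartheta=1$ exactly on $X_L$. On a fixed
neighborhood of $o$ in $X$, each derivative of $\tilde\psi$ is bounded
by $\|\psi\|_{L^2}$ times a polynomial in $n$.
\end{lemma}

\begin{proof}
Put $\vartheta(gK)=|(e^\mu)^\natural(\theta(g)g^{-1})|$. Let
$g=n_1lk\in U\cap NL_\C K_\C$. By Mostow's decomposition \cite{Mos} we
can take $l=l_1\exp A$ with $l_1\in L$ and $A\in i\fq_L$. Then
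$$\theta(g)g^{-1}=\theta(n_1)\,l'\,n_1^{-1},\qquad
l'=\theta(l_1)\exp(-2A)\,l_1^{-1}.$$
The operator $\pi^L_\gL(\exp A)$ is positive, and $\gL-2n\mu$ is
dominant by (\ref{e:supp}). Hence (\ref{e:Gauss}) gives
$$\|\pi_\gL^L(l^{-1})\|^2=\|\pi^L_\gL(l')\|
=\vartheta^{2n}\|\pi^L_{\gL-2n\mu}(l')\|\le\vartheta^{2n}.$$
So $|\psi(l)|\le Cn^C\vartheta^n\|\psi\|_{L^2}$. The components $n_1$
and $l'$ are regular functions on $\theta(N)L_\C N$. In a faithful
representation they and their inverses are therefore
$O(\vartheta^{-C})$. The same follows for $l$, and then for $k$. This
proves the estimate.

Clearly $\vartheta=1$ on $X_L$. Conversely, if $\vartheta(gK)=1$, then
$\theta(g)g^{-1}\in L$. Approximate $g$ by points of the dense set.
Along them $n_1\to e$ and $A\to0$, so $gK\in X_L$. Finally, near $o$
each derivative of $\tilde\psi$ is a combination, with fixed smooth
coefficients, of extensions of left derivatives of $\psi$. The estimate
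applies to these as well.
\end{proof}

\section{Proof of the main theorem}
\label{s:proof}

We prove Theorem \ref{t:main}(i) on $X\times\R^m$. If $X$ is a point,
this is the Euclidean theorem. Otherwise we assume it for all
$X_L\times\R^m$.

We consider families $h_n$ of sections, $n=1,2,4,\dots$, which may
depend smoothly on a parameter $g$ in an open subset of $U$. All
estimates are meant to hold for every derivative in $t$ and $g$, locally
uniformly in $g$. A family is {\it rapid} if all its derivatives are
$O(n^{-s})$ for every $s$. It is {\it negligible} if, on a fixed
neighborhood of $(o,0)$ in $X_\C\times\R^m$, it is holomorphic in the
first variable and $O(e^{-cn})$ for a fixed $c>0$. The sum of a
negligible family belongs to $\cA$. We use the same terms on $X_L$.

\begin{lemma}\label{l:negl}
Let $h_n$ be a polynomially bounded family, defined on all of $X$ or of
$X_L$ for $t$ near $0$, whose highest weights are $O(n)$.

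{\rm (a)} If $h_n=O(e^{-cn})$ on a real neighborhood of $(o,0)$, then
$h_n$ is negligible.

{\rm (b)} On $X_L$, suppose that the highest weights satisfy
$\gL+\rho\in\cX\cap\supp w_{P,n}$. If $zh_n$ is negligible for an
elliptic $z$, then so is $h_n$.
\end{lemma}

\begin{proof}
(a) The holomorphic extension is $O(e^{Cn})$ on a fixed complex
neighborhood of $o$. Apply the two constants theorem in one coordinate
at a time. The harmonic measure of a real interval tends to $1$ as its
midpoint is approached, and the claim follows.

(b) Let $\bar z$ be the polynomial with conjugate coefficients, and put
$z_n=z\bar z/(C_2n)^{2\deg z}$. If $C_2$ and $n$ are large,
(\ref{e:ell}) shows that $z_n$ takes values in a fixed interval
$[c_2,1]$, $c_2>0$, at the points $\gL+\rho$ in question. For $s\le n$,
$$h_n=(1-z_n)^sh_n+\textstyle\sum_{i<s}(1-z_n)^iz_nh_n.$$
The first term is $O(n^C(1-c_2)^s)$. Apply Cauchy's inequalities on $s$
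nested polydiscs, whose radii differ by $c/s$. At each step $1-z_n$ has
norm at most $C$, so the sum is $O(C^se^{-cn})$ near $(o,0)$. Take
$s=\lfloor\delta n\rfloor$ with $\delta$ small, and use (a).
\end{proof}

Let $f$ be a smooth germ with $D'f=0$. Extend it to a compactly
supported smooth section on $X\times\R^m$. Fix $P$, and put
$$b_{n,g}=B_{w_{P,n}}(g^{-1}\cdot f),\qquad
\beta_{n,g}=b_{n,g}|_{X_L\times\R^m}.$$
These families are rapid, since $f$ is smooth, and
$b_{n,g}=\tilde\beta_{n,g}$. Let $U_1$ be a neighborhood of $K$ in $U$,
so small that $g^{-1}\cdot D'f$ vanishes on a fixed neighborhood of
$(o,0)$ for all $g\in U_1$.

\begin{lemma}\label{l:solve}
There is a rapid family $v_{n,g}$, $g\in U_1$, on a fixed neighborhood
of $(o,0)$ in $X\times\R^m$, such that $Dv_{n,g}-b_{n,g}$ is
negligible.
\end{lemma}

\begin{proof}
We omit the indices. We have $D'b=B_{w_{P,n}}(g^{-1}\cdot D'f)$, which
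is negligible by (\ref{e:B}) and Lemmas \ref{l:kernel} and
\ref{l:negl}(a). Hence so is its restriction $D'_L\beta$. Let $E$ be a
compatibility operator for $D_L$. By Corollary \ref{c:comp} and Lemma
\ref{l:negl}(b), $E\beta$ is negligible.

Now use the induction hypothesis and Lemma \ref{l:lift} twice. First
apply them to the operator $E$ and the data $e^{cn}E\beta$, which are
rapid near $(o,0)$ for small $c$. We obtain $\beta'$ with
$E\beta'=E\beta$ and $\beta'=O(e^{-cn})$ with all derivatives, on a
fixed neighborhood. Then apply them to $D_L$. We obtain a rapid family
$\psi_0$ with $D_L\psi_0=\beta-\beta'$ on a smaller fixed neighborhood.
Multiplying by a cutoff function, we may assume that $\psi_0$ is defined
on all of $X_L$, for $t$ near $0$.

Let $\Xi$ be the operator that multiplies the $L$-type $\gL$ by
$w'_{P,n}(\gL+\rho)$. It is convolution on $L$ with the kernel of Lemma
\ref{l:kernel}. It commutes with $D_L$, and $\Xi\beta=\beta$. Put
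$\psi=\Xi\psi_0$. This family is rapid, and
$$D_L\psi-\beta=\Xi(D_L\psi_0-\beta).$$
The section in parentheses is bounded, and exponentially small near
$(o,0)$. By Lemmas \ref{l:kernel} and \ref{l:negl}(a), $D_L\psi-\beta$
is negligible.

Take $v=\tilde\psi$. It is rapid near $(o,0)$ by Lemma \ref{l:beam}.
Moreover $Dv-b=(D_L\psi-\beta)^\sim$ is negligible, because the
projection along $N$ is holomorphic near $o$.
\end{proof}

Choose a neighborhood $U_2$ of $K$, relatively compact in $U_1$. We take
it so small that for $g\in U_2$ the translates $g\cdot v_{n,g}$ are
defined, and $g\cdot(Dv_{n,g}-b_{n,g})$ is negligible, on a fixed
neighborhood of $(o,0)$. Choose $\omega\in C_c^\infty(U_2)$ such that
$\omega^L(g)=\int_L\omega(gl)\,dl$ equals $1$ near $KL$. The section
$g\cdot b_{n,g}$ depends only on $gL$. Hence (\ref{e:rep}) gives
$$\sum_\gL w_{P,n}(\gL+\rho)f_\gL=
\int_U\omega(g)\,g\cdot b_{n,g}\,dg+
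\int_U(1-\omega^L(g))\,g\cdot b_{n,g}\,dg.$$
In the last integral, $g^{-1}\cdot o$ stays at a positive distance from
$X_L$. So that integral is negligible by Lemmas \ref{l:beam} and
\ref{l:negl}(a). The first integral differs by a negligible family from
$Du_{P,n}$, where
$$u_{P,n}=\int_U\omega(g)\,g\cdot v_{n,g}\,dg.$$

The family $u_{P,n}$ is rapid, so $u_1=\sum_{P,n}u_{P,n}$ is smooth near
$(o,0)$. By (\ref{e:part}), $f-Du_1$ is the sum of a $U$-finite section
and of negligible families. Hence it belongs to $\cA(\tau_1)$. It is
annihilated by $D'$, so Theorem \ref{t:hol} gives $u_2\in\cA(\tau_0)$
with $f=D(u_1+u_2)$. With Lemma \ref{l:lift}, this proves part (i).

For part (ii) we return to a general compact $U$. By (i) and the open
mapping theorem, there is an $s$ such that solutions can be chosen with
$L^2$-norm near $o$ bounded by a $C^s$-norm of $f$. Left convolution by
test functions on $U$ commutes with $D$ and $D'$. By regularization and
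weak compactness, every $f$ of class $C^s$ on $\Omega$ with $D'f=0$ has
a solution in $L^2$ near $o$.

Now let $f$ be a distribution with $D'f=0$ near the closure of
$\Omega$. A parametrix for a high power $\Delta_U^j$ of the Laplacian of
$U$ gives $f=\Delta_U^j(\phi_1*f)+\phi_2*f$ on $\Omega$, where the
$\phi_i$ have small support and the $\phi_i*f$ are of class $C^s$. Both
are annihilated by $D'$, and $\Delta_U$ commutes with $D$. This proves
(ii). \qed

\section{Examples}
\label{s:ex}

For the trivial bundle, $\cP(1)$ is free over $\D(X)$, since $S(\fq)$ is
free over $S(\fq)^K$ (see \cite{KR}). The compatibility conditions of a
matrix over $\D(X)$ can therefore be computed inside this polynomial
algebra, and Theorem \ref{t:main} takes the following form.

\smallskip
{\it Let $D_{ij}\in\D(X)$. The system $\sum_jD_{ij}u_j=f_i$, with smooth
right hand sides, has smooth local solutions if and only if
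$\sum_iE_if_i=0$ for all $E_i\in\D(X)$ such that $\sum_iE_iD_{ij}=0$ for
every $j$.}
\smallskip

In particular, this applies to all systems of bi-invariant equations on
a compact Lie group.

The conclusion cannot be made global. On $S^2\times S^2$ consider the
invariant operator with eigenvalues
$(l+\frac12)^2-\alpha^2(l'+\frac12)^2$, where $l,l'$ are the degrees of
the spherical harmonics. If $\alpha$ is irrational, the operator is
injective on $C^\infty$ with dense range. If in addition $\alpha$ is
approximated to arbitrarily high order by quotients of odd integers,
then it is not surjective.

Nor does the theorem extend to all compact Gelfand pairs. On
$S^3={\rm U}(2)/{\rm U}(1)$, the tangential Cauchy--Riemann operator is
an invariant operator from functions to sections of a line bundle. It
has no compatibility conditions, and by Lewy's theorem \cite{Lewy} it is
not locally solvable.

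\end{document}
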